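# Radial projections of self-similar measures and Graham-type problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every self-similar measure on $\mathbb R^d$ of dimension greater than $d-1$ has an absolutely continuous radial projection from every point. The same is true for Cartesian products of self-similar measures, and no separation or arithmetic condition is needed. As an application, we obtain a metrical version, with the conjectured threshold and counting exponent, of Graham's problem on integers with restricted digits in several bases.

## 1. Introduction

A well-known question of Graham, which goes back to [5], asks whether $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$. By Kummer's theorem, this happens exactly when all the digits of $n$ in base $p$ are less than $p/2$, for $p=3,5,7$. The usual heuristic [18] predicts $X^{h+o(1)}$ such integers up to $X$, where
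$$
h=\frac{\log 2}{\log 3}+\frac{\log 3}{\log 5}+\frac{\log 4}{\log 7}-2=0.0259\ldots; \tag{1.1}
$$
see [2] for recent progress. Geometrically, the question concerns half-lines from the origin that meet a product of three Cantor sets, of dimension $2+h$. Yu [22] deduced a positive answer from Schanuel's conjecture and a conjecture on the radial projections of such products.

For $d\ge2$ and $x$ in $\mathbb R^d$, the radial projection from $x$ is the map
$$
\pi_x:\mathbb R^d\setminus\{x\}\to S^{d-1},\qquad \pi_x(y)=\frac{y-x}{|y-x|}.
$$
A set $K$ is *visible from $x$* if $\pi_x(K\setminus\{x\})$ has positive surface measure. After work of Marstrand [10] and of Mattila and Orponen [12], the sharp result for general sets was obtained by Orponen [14].

**Theorem O.** *Let $K\subset\mathbb R^d$ be a Borel set of Hausdorff dimension $\dim K>d-1$. The points from which $K$ is not visible form a set of dimension at most $2(d-1)-\dim K$.*

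This says nothing about a prescribed centre, such as the origin. For the sets and measures that arise from digit restrictions, one expects no exceptional centre at all.

**Problem.** *Let $\mu$ be a self-similar measure on $\mathbb R^d$, or a product of self-similar measures, of dimension greater than $d-1$. Is $\pi_x\mu$ absolutely continuous for every $x$?*

For missing-digit measures this is the subject of Yu's paper [23], which gives a positive answer when the Fourier $\ell^1$-dimension is sufficiently close to $d$. Banaji and Yu [1] obtained visibility for products of two self-similar subsets of the line whose dimensions are large enough. Near the threshold $d-1$, the method of Hochman and Shmerkin [8] gives, in many cases, the weaker conclusion that the projection has full dimension.

In this note we solve the Problem in every dimension, and deduce that the heuristic behind (1.1) gives the correct exponent for a set of dilations of positive measure. We do not answer Graham's question itself, and we make no claim about interior points of radial projections, which are what [22] requires.

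Section 2 contains the statements and Section 3 the lemmas. The proofs occupy Sections 4 and 5, and Section 6 collects some complements.

We write $f\mu$ for the image of a measure $\mu$ under a map $f$, and $B(y,\rho)$ for a closed ball. The positive constants $c$, $C$, and those implied by $\ll$ and $O(\cdot)$, may depend on the measure and on the exponents that have been fixed, but never on the scales.

## 2. Main results

A probability measure $\mu$ on a Euclidean space is *self-similar* if
$$
\mu=\sum_i p_i\,f_i\mu,\qquad f_i(y)=r_iO_iy+t_i,
$$
where the sum is finite, $p_i>0$, $0<r_i<1$, and the matrices $O_i$ are orthogonal. Its support is a *self-similar set*. The ratio $\log\mu(B(y,\rho))/\log\rho$ converges $\mu$-almost everywhere, as $\rho\to0$, to a constant $\dim\mu$; see [7]. Consequently, dimensions add under products of such measures.

**Theorem 1.** *Let $d\ge2$ and $k\ge1$. Let $\mu=\mu_1\times\cdots\times\mu_k$ be a measure on $\mathbb R^d=\mathbb R^{d_1}\times\cdots\times\mathbb R^{d_k}$ whose factors are self-similar. If $\dim\mu>d-1$, then $\pi_x\mu$ is absolutely continuous for every $x$ in $\mathbb R^d$.*

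Overlaps, unequal ratios, arbitrary weights and arbitrary rotations are all allowed.

As in [8], we replace $\pi_x$ on small pieces of $\mu$ by linear projections. The directions of these projections are distributed according to $\pi_x\mu$ itself. Hence a lower bound for the dimension of $\pi_x\mu$ can be inserted in the exceptional set estimate of Falconer [6] and of Peres and Schlag [16], and this returns a better lower bound. A bootstrap of this kind for radial projections appears in the work of Orponen, Shmerkin and Wang [15], where the centre ranges over a set of positive dimension. We can fix the centre because the shape of a small piece carries very little information about its position (Lemma 4).

The proof also gives Marstrand's lower bound for slices, at every centre.

**Theorem 2.** *Let $\mu$ and $x$ be as in Theorem 1. For $\pi_x\mu$-almost every $\theta$, the half-line $x+\mathbb R_{>0}\,\theta$ meets the support of $\mu$ in a set of Hausdorff dimension at least $\dim\mu-(d-1)$.*

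For sets, we obtain the following statement.

**Theorem 3.** *Let $K\subset\mathbb R^d$ be a self-similar set or a product of self-similar sets. If $\dim K>d-1$, then $K$ is visible from every point.*

The inequality must be strict, by a result of Simon and Solomyak [20].

**Theorem SS.** *A planar self-similar set of dimension one which satisfies the open set condition and is not contained in a line is visible from no point.*

Since $\pi_x$ is locally Lipschitz, sets of dimension less than one are never visible. We thus get a dichotomy.

**Corollary 1.** *Let $K$ be a planar self-similar set which satisfies the open set condition and is not contained in a line. If $\dim K>1$, then $K$ is visible from every point. Otherwise it is visible from none.*

We now return to digits. For $j=1,\dots,d$, let $b_j\ge2$ be an integer, and let $D_j\subset\{0,\dots,b_j-1\}$ contain $0$ and at least one other digit. Let $\mathcal A_j$ be the set of non-negative integers whose base $b_j$ digits lie in $D_j$. Let $\mathcal C_j$ be the set of non-negative real numbers having a base $b_j$ expansion with all digits in $D_j$. Put
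$$
h=\sum_{j=1}^d\frac{\log \#D_j}{\log b_j}-(d-1).
$$
For $\alpha=(\alpha_2,\dots,\alpha_d)$ in $\mathbb R_{>0}^{d-1}$, define
$$
Z(\alpha)=\{\xi\in\mathcal C_1:\ \alpha_j\xi\in\mathcal C_j\ \text{ for } 2\le j\le d\},
$$
$$
N_\alpha(X)=\#\{1\le n\le X:\ n\in\mathcal A_1,\ \lfloor\alpha_jn\rfloor\in\mathcal A_j\ \text{ for } 2\le j\le d\}.
$$

**Theorem 4.** *If $h>0$, then*
$$
\dim Z(\alpha)=\limsup_{X\to+\infty}\frac{\log N_\alpha(X)}{\log X}=h \tag{2.1}
$$
*for a set of $\alpha$ of positive Lebesgue measure. If, in addition, $1/\log b_1,\dots,1/\log b_d$ are linearly independent over $\mathbb Q$, then (2.1) holds for almost every $\alpha$. If $h<0$, then $Z(\alpha)=\{0\}$ and $N_\alpha$ is bounded for almost every $\alpha$.*

For $d=2$, the additional assumption only says that the two bases are multiplicatively independent. Graham's question is the case $\alpha_2=\alpha_3=1$ of the next statement.

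**Corollary 2.** *For a set of pairs $(\alpha_2,\alpha_3)$ of positive Lebesgue measure, there are infinitely many $n$ such that*
$$
3\nmid\binom{2n}{n},\qquad 5\nmid\binom{2\lfloor\alpha_2n\rfloor}{\lfloor\alpha_2n\rfloor},\qquad 7\nmid\binom{2\lfloor\alpha_3n\rfloor}{\lfloor\alpha_3n\rfloor},
$$
*and their counting function has upper exponent (1.1).*

## 3. Auxiliary results

Let $\mu$ be a product of self-similar measures, with support $K$, and let $0<r<1$. For one factor, let $\mathcal W_r$ be the set of words whose contraction ratio is at most $r$, while all their proper prefixes have ratio greater than $r$. For several factors, let $\mathcal W_r$ be the set of tuples consisting of one such word for each factor. To $u$ in $\mathcal W_r$ correspond a weight $p_u$ and an affine map $f_u$, and
$$
\mu=\sum_{u\in\mathcal W_r}p_u\,f_u\mu .
$$
We write the linear part of $f_u$ as $rA_u$. The matrices $A_u$ and $A_u^{-1}$ are uniformly bounded. Each $f_u\mu$ is again a product of self-similar measures, of the same dimension as $\mu$. The symbol $\mathbb P$ refers to choosing $u$ with probability $p_u$.

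The first lemma is a form of the continuity of the $L^q$-dimensions at $q=1^+$. Its proof follows [17] and [19].

**Lemma 1.** *Let $0\le s<\dim\mu$. There is $c>0$ such that, for $\lambda\ge1$,*
$$
\mu\{y:\ \mu(B(y,\rho))>\lambda\rho^s\ \text{for some }\rho>0\}\ll\lambda^{-c}.
$$

*Proof.* The estimate is trivial for $s=0$, whatever the measure. Since a ball lies in a product of balls, it is enough to treat one factor. For $0<\tau\le1$, set
$$
M(\rho)=\int\mu(B(y,\rho))^\tau\,d\mu(y).
$$
The constants in (3.1) and (3.2) below do not depend on $\tau$. Let $a\ge1$, let $Q$ run through a grid of cubes of diameter $\rho$, and let $Q^*$ be the $a\rho$-neighbourhood of $Q$. The inequalities of Hölder and Minkowski give
$$
M(a\rho)\le\sum_Q\mu(Q)\mu(Q^*)^\tau\le C_a^\tau\sum_Q\mu(Q)^{1+\tau}\le C_a^\tau M(\rho). \tag{3.1}
$$
Now let the cubes have diameter $r\rho$, with $r,\rho<1$. By Jensen's inequality,
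$$
\mu(Q)^{1+\tau}\le\Bigl(\sum_{v\in\mathcal W_r:\ f_vK\cap Q\ne\emptyset}p_v\Bigr)^{\tau}\sum_{u\in\mathcal W_r}p_u\,\bigl(f_u\mu(Q)\bigr)^{1+\tau}.
$$
If $f_uK$ meets $Q$, the sum in brackets is at most $\mu(B(y,Cr))$ for every $y$ in $f_uK$. Moreover, $\sum_Q(f_u\mu(Q))^{1+\tau}\le M(C\rho)$. Summing over $Q$ and using (3.1), we get
$$
M(r\rho)\le C^\tau M(r)M(\rho). \tag{3.2}
$$

Fix $s'$ with $s<s'<\dim\mu$. By Fatou's lemma, there is $\rho_0<1$ such that
$$
C\exp\int\log\mu(B(y,\rho_0))\,d\mu(y)<\rho_0^{s'} .
$$
The exponential is the limit of $M(\rho_0)^{1/\tau}$ as $\tau\to0$. Hence we can fix $\tau$ with $C^\tau M(\rho_0)\le\rho_0^{s'\tau}$, and (3.2) yields $M(\rho_0^j)\le\rho_0^{js'\tau}$ for $j\ge0$. The set where $\mu(B(y,\rho_0^j))>\lambda\rho_0^{(j+1)s}$ therefore has measure $\ll\lambda^{-\tau}\rho_0^{j(s'-s)\tau}$. It remains to sum over $j$. ∎

Distances between matrices are measured in the operator norm.

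**Lemma 2.** *Let $\Gamma$ be a dense subgroup of a compact connected semisimple group $S$ of orthogonal matrices. There are a finite symmetric set $\Omega\subset\Gamma$ and a constant $C$ such that, for $0<\varepsilon\le1/3$, every element of $S$ lies within $\varepsilon$ of a product of at most $C(\log 1/\varepsilon)^C$ elements of $\Omega$.*

*Proof.* The group $\Gamma$ contains a finitely generated dense subgroup [3]. The assertion is then the Solovay–Kitaev theorem; see [4] and [21] for general semisimple groups. ∎

Next we use the standard passage from a diameter bound to a mixing bound, as in [4] and [21].

**Lemma 3.** *Let $X_1,X_2,\dots$ be independent random matrices, equal to $O_i$ with probability $p_i$. Let $G$ be the closed group generated by the $O_i$, and let $S$ be the commutator subgroup of its identity component $G^0$. There is $C$ such that, for $T\ge3$, for $j\ge C(\log T)^C$, and for every $B\subset G$ of diameter at most $1/T$,*
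$$
\mathbb P(X_1\cdots X_j\in B)\ll T^{-\dim S}.
$$

*Proof.* The group $S$ is closed, connected, semisimple and normal in $G$. We may assume that it is not trivial.

For a word $v$, write $O_v$ for the corresponding product. Let $\Gamma_q$ be the group generated by the $O_v^{-1}O_{v'}$, where $v$ and $v'$ have length $q$. Both $\Gamma_q$ and $O_i^{-1}\Gamma_qO_i$ lie in $\Gamma_{q+1}$. Put $\Gamma=\bigcup_q\Gamma_q$, and let $H$ be its closure. Then $O_i^{-1}HO_i\subset H$. A closed subsemigroup of a compact group is a group, so $H$ is normal in $G$.

All the $O_i$ have the same image in $G/H$. Thus $G/H$ is abelian and $S\subset H$. Since $G^0$ is open, the closure of $\Gamma\cap G^0$ contains $S$. Taking commutators and using $[S,S]=S$, we see that $\Gamma\cap S$ is dense in $S$. Apply Lemma 2 to this subgroup, and fix $q$ such that $\Omega\subset\Gamma_q$.

On $L^2(G)$, put $R_aF(g)=F(ga)$ and $\mathcal P=\sum_ip_iR_{O_i}$. Define
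$$
F(g)=\max\{0,1-T\operatorname{dist}(g,B)\},\qquad \overline F=\int_SR_\sigma F\,d\sigma,\qquad F_j=\mathcal P^j(F-\overline F).
$$
We have $0\le\overline F\ll T^{-\dim S}$, and therefore
$$
\mathbb P(X_1\cdots X_j\in B)\le\mathcal P^jF(1)\le |F_j(1)|+O(T^{-\dim S}). \tag{3.3}
$$
Each $F_j$ is $2T$-Lipschitz and bounded by $1$. As $S$ is normal, $F_j$ has mean zero on every coset of $S$. Put
$$
\Delta_j^2=\|F_j\|_2^2-\|F_{j+q}\|_2^2=\frac12\sum_{|v|=|v'|=q}p_vp_{v'}\|R_{O_v}F_j-R_{O_{v'}}F_j\|_2^2 .
$$
Then $\|R_\omega F_j-F_j\|_2\ll\Delta_j$ for $\omega$ in $\Omega$. By Lemma 2, every $\sigma$ in $S$ satisfies
$$
\|R_\sigma F_j-F_j\|_2\ll(\log1/\varepsilon)^C\Delta_j+T\varepsilon .
$$
Averaging over $\sigma$ gives the same bound for $\|F_j\|_2$. Hence either $\|F_j\|_2\ll T\varepsilon$, or
$$
\|F_{j+q}\|_2^2\le\bigl(1-c(\log1/\varepsilon)^{-2C}\bigr)\|F_j\|_2^2 .
$$
These norms do not increase with $j$. It follows that $\|F_j\|_2\ll T\varepsilon$ once $j$ exceeds a constant multiple of $(\log1/\varepsilon)^{2C+1}$.

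Finally, the Lipschitz bound gives $|F_j(1)|^{2+\dim G}\ll T^{\dim G}\|F_j\|_2^2$. We take for $\varepsilon$ a sufficiently large fixed power of $1/T$, and conclude by (3.3). ∎

**Lemma 4.** *There is $\kappa$ in $(0,1/2)$ with the following property. Let $r$ be small, put $\ell=\log(1/r)$, and assume that*
$$
\ell^\kappa\le\log T\le2\ell^\kappa. \tag{3.4}
$$
*Then $\{A_u:u\in\mathcal W_r\}$ has a partition into sets $B$ of diameter at most $1/T$ such that*
$$
\sum_B\ \max_{w\in\mathcal W_{\sqrt r}}\mathbb P(A_u\in B\mid u\text{ extends }w)\le\ell^{C}. \tag{3.5}
$$

*Proof.* The left-hand side is multiplicative over the factors of $\mu$, so we treat one factor. The words of $\mathcal W_r$ have length $O(\ell)$, so their ratios take at most $\ell^C$ values. It is thus enough to partition the orthogonal parts $O_u$.

Let $G$ and $S$ be as in Lemma 3. The group $G/S$ has the abelian subgroup $G^0/S$ of finite index, so its finitely generated subgroups have polynomial growth. Hence the $O_u$ lie in at most $\ell^C$ cosets of $S$. They can be partitioned into $O(\ell^CT^{\dim S})$ sets $B$ of diameter at most $1/T$.

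If $u=wv$, the length of $v$ lies between $c\ell$ and $C\ell$. For $\kappa$ small enough, Lemma 3 gives
$$
\mathbb P(O_u\in B\mid u\text{ extends }w)\le\sum_{c\ell\le j\le C\ell}\mathbb P(X_1\cdots X_j\in O_w^{-1}B)\ll\ell\,T^{-\dim S}.
$$
Summing over $B$ proves the lemma. ∎

When the $O_i$ commute, as they do for Theorem 4, the group $S$ is trivial and Lemmas 2 and 3 are not needed.

From now on we assume that $\dim\mu>d-1$. We put $m=d-1$ and fix $t$ and $s$ with
$$
m<t<s<\dim\mu\le d .
$$
The last lemma is a discretised form of the exceptional set estimate of [6] and [16].

**Lemma 5.** *Fix $\beta>\eta>0$ and $C_0\ge1$. For $T\ge3$, there are a measure $\mu'\le\mu$ of mass $1-O(T^{-c})$ and a set $\mathcal E\subset S^{d-1}$, covered by $O(T^{m-\beta+\eta})$ balls of radius $2/T$, with the following property. Let $L:\mathbb R^d\to\mathbb R^m$ be a linear map whose $m$ singular values lie in $[1/C_0,C_0]$ and whose kernel does not meet $\mathcal E$. Then*
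$$
\int_{|\xi|\le T}|\widehat{L\mu'}(\xi)|^2(1+|\xi|)^{t-m}\,d\xi\le T^\beta. \tag{3.6}
$$

*Proof.* Let $\mu'$ be the restriction of $\mu$ to the complement of the set in Lemma 1, with $\lambda=T^\eta$. Its $t$-energy is $O(T^\eta)$. The Fourier formula for the energy [11, Lemma 12.12] gives
$$
\int|\widehat{\mu'}(\zeta)|^2(1+|\zeta|)^{t-d}\,d\zeta\ll T^\eta. \tag{3.7}
$$
Put $\Phi(\zeta)=\sup_{|\zeta'-\zeta|\le1}|\widehat{\mu'}(\zeta')|^2$. We have $\widehat{\mu'}=\widehat{\mu'}*\widehat\chi$ for a fixed smooth cut-off $\chi$ equal to $1$ on $K$. By the Cauchy–Schwarz inequality, $\Phi$ is bounded by the convolution of $|\widehat{\mu'}|^2$ with a fixed rapidly decreasing function. So (3.7) also holds with $\Phi$ in place of $|\widehat{\mu'}|^2$.

For a unit vector $\theta$, set
$$
J(\theta)=\int_{|\zeta\cdot\theta|\le C_0+1}\Phi(\zeta)(1+|\zeta|)^{t-m}\,d\zeta .
$$
A given $\zeta$ belongs to this slab for a set of $\theta$ of measure $O(1/(1+|\zeta|))$. Hence $\int J(\theta)\,d\theta\ll T^\eta$.

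Let $\mathcal E$ be the set of unit vectors in the kernels of those $L$ which have singular values in $[1/C_0,C_0]$ and violate (3.6). Let $e$ be such a vector, associated with $L$, and let $|\theta-e|\le1/T$. The map
$$
(\xi,z)\mapsto L^*\xi+ze,\qquad |\xi|\le T,\quad |z|\le1,
$$
has Jacobian comparable to $1$, and its image lies in the slab defining $J(\theta)$. Since $|\widehat{L\mu'}(\xi)|^2\le\Phi(L^*\xi+ze)$, we get $J(\theta)\gg T^\beta$. Thus a maximal $2/T$-separated subset of $\mathcal E$ has $O(T^{m-\beta+\eta})$ elements. ∎

## 4. Proof of Theorem 1

After a translation, we may assume that $x=0$. Since $\mu$ has no atoms, the total weight of the $u$ in $\mathcal W_r$ for which $f_uK$ meets $B(0,\sqrt r)$ tends to $0$ with $r$. For small $r$, on each of the other pieces some coordinate is non-zero and of constant sign. It suffices to prove Theorems 1 and 2 for each of these pieces. We may therefore assume that one coordinate, which we call $y_1$, is non-zero and of constant sign on $K$. We replace $\pi_0$ by the chart
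$$
\Pi(y)=(y_2/y_1,\dots,y_d/y_1)\in\mathbb R^m,
$$
and we put $\nu=\Pi\mu$ and $\nu_u=\Pi f_u\mu$.

Fix $y^0$ in $K$. For $u$ in $\mathcal W_r$, set $a_u=f_u(y^0)$ and $L_u=d\Pi(a_u)A_u$. The singular values of $L_u$ lie in a fixed interval $[1/C_0,C_0]$, and its kernel is spanned by $A_u^{-1}a_u$. By Taylor's formula,
$$
\Pi(f_uy)=\Pi(a_u)+rL_u(y-y^0)+O(r^2),\qquad y\in K. \tag{4.1}
$$

A quantity depending on a small scale $\rho$ will be called *negligible* if it is $O_A((\log1/\rho)^{-A})$ for every $A$. Under (3.4), negligibility at scale $1/T$ and negligibility at scale $r$ are equivalent. For $\gamma>0$, consider the following property.

$(P_\gamma)$ *The supremum of $\nu(E)$, over the Borel sets $E$ covered by at most $\rho^{\gamma-m}$ balls of radius $\rho$, is negligible.*

This is trivially true for $\gamma>m$. Let $\gamma_0\in[0,m]$ be the infimum of the $\gamma$ for which it holds. For $\gamma>\gamma_0$, the conclusion remains valid for sets covered by $O(\rho^{\gamma-m})$ balls of radius $O(\rho)$.

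*Step 1: few pieces are seen from an exceptional direction.* Let $\beta>\gamma_0$, and choose $\eta>0$ with $\beta-\eta>\gamma_0$. Let $r$ and $T$ satisfy (3.4), and let $\mu'$ and $\mathcal E$ be given by Lemma 5. Call $u$ in $\mathcal W_r$ *good* if $L_u$ satisfies (3.6), and *bad* otherwise. We claim that
$$
\mathbb P(u\text{ is bad})\ \text{ is negligible.} \tag{4.2}
$$

For each set $B$ of Lemma 4, fix $A_B$ in $B$. Suppose that $u$ is bad, that $A_u\in B$, and that $u$ extends $w\in\mathcal W_{\sqrt r}$. The direction of $A_u^{-1}a_u$ lies in $\mathcal E$. Every $y$ in $f_wK$ satisfies $|y-a_u|\ll\sqrt r\le1/T$. Hence the direction of $A_B^{-1}y$ is within $C/T$ of $\mathcal E$.

Let $E_B$ be the image under $\Pi$ of the set of all $y$ in $K$ with this last property. It is covered by $O(T^{m-\beta+\eta})$ balls of radius $O(1/T)$. So $\nu(E_B)$ is negligible, uniformly in $B$. The $w$ with $\Pi(f_wK)\subset E_B$ have total weight at most $\nu(E_B)$. Consequently,
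$$
\mathbb P(u\text{ is bad})\le\sum_B\nu(E_B)\max_w\mathbb P(A_u\in B\mid u\text{ extends }w),
$$
and (4.2) follows from (3.5).

*Step 2: we have $\gamma_0=0$.* Choose $\beta$ and $\gamma$ with
$$
\gamma_0<\beta<t,\qquad \beta m/t<\gamma<m .
$$
Let $u$ be good, and put $\sigma=L_u\mu'$. Use the trivial bound for $|\xi|\le T^{\beta/t}$ and (3.6) for larger $|\xi|$. This gives
$$
\int_{|\xi|\le T}|\widehat\sigma(\xi)|^2\,d\xi\ll T^{\beta m/t}.
$$
Let $I$ run through a grid of cubes of side $1/T$. Fix a non-negative Schwartz function $\chi$, at least $1$ on $[-1,1]^m$, with $\widehat\chi$ supported in the unit ball. Then
$$
\sum_I\sigma(I)^2\le\iint\chi(T(z-z'))\,d\sigma(z)\,d\sigma(z')\ll T^{-m+\beta m/t}.
$$
By the Cauchy–Schwarz inequality, a union of $O(T^{m-\gamma})$ of these cubes has $\sigma$-measure $O(T^{(\beta m/t-\gamma)/2})$. Recall that $r\le1/T$ and that $\mu-\mu'$ has mass $O(T^{-c})$. In view of (4.1), we obtain
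$$
\nu_u(E)\ll T^{-c}\quad\text{for every union $E$ of $O(T^{m-\gamma})$ cubes of side $r/T$.} \tag{4.3}
$$

Now choose powers of two $\rho_0>\rho_1>\cdots$, with $\rho_0$ small, such that $r=\rho_j$ and $T=T_j:=\rho_j/\rho_{j+1}$ satisfy (3.4). Let $I_j(z)$ be the dyadic cube of side $\rho_j$ containing $z$, and put
$$
H_j=\{z:\ \nu(I_{j+1}(z))>T_j^{\gamma-m}\,\nu(I_j(z))\}.
$$
Inside each dyadic cube of side $\rho_j$, the set $H_j$ consists of at most $T_j^{m-\gamma}$ cubes of side $\rho_{j+1}$. For $u$ in $\mathcal W_{\rho_j}$, the support of $\nu_u$ meets $O(1)$ dyadic cubes of side $\rho_j$. By (4.2) and (4.3), $\nu(H_j)$ is negligible at scale $\rho_j$.

Fix a small $\varepsilon>0$. Given a small $\rho$, let $j_0$ be the first index with $\rho_{j_0}\le\rho^\varepsilon$, and let $j_1$ be the last index with $\rho_{j_1}\ge\rho$. Then $\rho_{j_0}=\rho^{\varepsilon+o(1)}$ and $\rho_{j_1}=\rho^{1-o(1)}$. There are $O(\log1/\rho)$ indices $j$ with $j_0\le j<j_1$, so the union of the corresponding $H_j$ has negligible measure at scale $\rho$. Outside this union,
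$$
\nu(I_{j_1}(z))\le(\rho_{j_1}/\rho_{j_0})^{m-\gamma}\le\rho^{(1-2\varepsilon)(m-\gamma)} .
$$
A ball of radius $\rho$ meets $O(1)$ dyadic cubes of side $\rho_{j_1}$. Hence $(P_{\gamma'})$ holds for every $\gamma'>\gamma+2\varepsilon m$.

Letting $\varepsilon\to0$, then $\gamma\to\beta m/t$, and then $\beta\to\gamma_0$, we find that $\gamma_0\le\gamma_0m/t$. Since $m<t$, this forces $\gamma_0=0$.

*Step 3: absolute continuity.* We may now apply Step 1 with $\beta=(t-m)/4$. Let $\phi$ be a smooth, compactly supported probability density on $\mathbb R^m$. Put
$$
\phi_\delta(z)=\delta^{-m}\phi(z/\delta),\qquad \psi_\delta=\phi_\delta-\phi_{2\delta}.
$$
For small $\delta$, define
$$
T=\exp\bigl((\log1/\delta)^\kappa\bigr),\qquad r=r(\delta)=\delta\sqrt T .
$$
Then (3.4) holds. The function $\widehat{\psi_1}$ is rapidly decreasing and vanishes at $0$. As $0<t-m<1$, we have $|\widehat{\psi_1}(\xi)|^2\ll|\xi|^{t-m}$. For good $u$, Plancherel's theorem and (3.6) give
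$$
\|L_u\mu'*\psi_{\delta/r}\|_2^2\ll T^{\beta-(t-m)/2}+\int_{|\xi|>T}|\widehat{\psi_1}(\xi/\sqrt T)|^2\,d\xi\ll T^{-\beta}.
$$
This function is supported in a fixed ball, so its $L^1$-norm is $O(T^{-\beta/2})$.

Translating $\psi_\delta$ by $O(r^2)$ changes it by $O(r^2/\delta)=O(r\sqrt T)$ in $L^1$. By (4.1), every good $u$ therefore satisfies
$$
\|\nu_u*\psi_\delta\|_1\ll T^{-\beta/2}+T^{-c}+r\sqrt T .
$$
For bad $u$, this norm is at most $2$. Together with (4.2), this shows that
$$
\Theta(\delta):=\sum_{u\in\mathcal W_{r(\delta)}}p_u\|\nu_u*\psi_\delta\|_1\quad\text{is negligible.} \tag{4.4}
$$
In particular, $\sum_j\|\nu*\psi_{2^{-j}}\|_1$ converges. Thus the functions $\nu*\phi_{2^{-j}}$ converge in $L^1$. They also converge weakly to $\nu$, so $\nu$ is absolutely continuous. ∎

## 5. Proofs of Theorems 2, 3, and 4

*Proof of Theorem 2.* We keep the reduction and the notation of Section 4. Let $g$ be the density of $\nu$. Since $p_v\nu_v\le\nu$, each $\nu_v$ also has a density $g_v$. Disintegrate $\mu=\int\mu^z\,dz$, where $\mu^z$ is a measure of mass $g(z)$ on $K\cap\Pi^{-1}(z)$.

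Fix a small $\varepsilon>0$. Let $\rho$ be a small power of two, and let $\delta_0$ be the largest power of two not exceeding $\rho^{1+\varepsilon}$. For $\delta\le\delta_0$ we have $r(\delta)\le\rho$, so $\mathcal W_{r(\delta)}$ refines $\mathcal W_\rho$. The triangle inequality gives
$$
\sum_{v\in\mathcal W_\rho}p_v\|g_v-\nu_v*\phi_{\delta_0}\|_1\le\sum_{j\ge1}\Theta(2^{-j}\delta_0), \tag{5.1}
$$
which is negligible by (4.4).

Let $Q$ be a dyadic cube of side $\rho$ in $\mathbb R^d$. Write $v\sim Q$ when $v\in\mathcal W_\rho$ and $f_vK$ meets $Q$. For almost every $z$,
$$
\mu^z(Q)\le\sum_{v\sim Q}p_vg_v(z).
$$
Call $Q$ *heavy* if $\sum_{v\sim Q}p_v>\rho^{s-\varepsilon}$. Every point $y$ of a heavy cube satisfies $\mu(B(y,C\rho))>\rho^{s-\varepsilon}$. By Lemma 1, the heavy cubes have total measure $O(\rho^{c\varepsilon})$.

Put $e_Q(z)=\mu^z(Q)$ if $Q$ is heavy, and
$$
e_Q(z)=\sum_{v\sim Q}p_v\,|g_v-\nu_v*\phi_{\delta_0}|(z)
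$$
otherwise. Since $\nu_v*\phi_{\delta_0}\ll\delta_0^{-m}$, in both cases we have
$$
\mu^z(Q)\le C\rho^{s-m-\varepsilon d}+e_Q(z). \tag{5.2}
$$

Each $f_vK$ meets $O(1)$ of the cubes. By (5.1) and the bound for heavy cubes, $\sum_Q\|e_Q\|_1$ is negligible at scale $\rho$. Hence, for almost every $z$, the sum of $e_Q(z)$ over all small dyadic cubes, of all sizes, is finite.

Take such a $z$ with $g(z)>0$. If $K\cap\Pi^{-1}(z)$ is covered by distinct dyadic cubes of sufficiently small sides $\rho_i$, then (5.2) gives $C\sum_i\rho_i^{s-m-\varepsilon d}\ge g(z)/2$. So this slice has dimension at least $s-m-\varepsilon d$. We conclude by letting $\varepsilon\to0$ and $s\to\dim\mu$ along sequences. ∎

*Proof of Theorem 3.* Let $K_j$ be a factor of $K$, and let $s_j$ be its upper box dimension. Then $\sum_js_j\ge\dim K>d-1$. Given $\varepsilon>0$, there are arbitrarily small $r$ for which a maximal pairwise disjoint family of pieces $f_uK_j$, with $u\in\mathcal W_r$, has at least $r^{-s_j+\varepsilon}$ members. With equal weights, the corresponding maps define a strongly separated self-similar measure supported in $K_j$. Its dimension is at least $s_j-2\varepsilon$ when $r$ is small. For small $\varepsilon$, Theorem 1 applies to the product of these measures. ∎

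*Proof of Theorem 4.* We start with the upper bounds. The product of the $\mathcal C_j$ has dimension $m+h$, and $\Pi$ is locally Lipschitz on $\{y_1>0\}$. If $h<0$, the image of this product is a null set. If $h>0$, almost every fibre has dimension at most $h$, by [11, Theorem 7.7].

For $a$ in $\mathcal A_1\times\cdots\times\mathcal A_d$ with $a_1\ge1$, put
$$
R_a=\prod_{j=2}^d\Bigl[\frac{a_j}{a_1},\frac{a_j+1}{a_1}\Bigr).
$$
Then $N_\alpha(X)$ is the number of $a$ with $a_1\le X$ and $\alpha\in R_a$. A fixed bounded set meets $O(X^{m+h})$ of the cubes $R_a$ with $X<a_1\le2X$. So the integral of $N_\alpha(2X)-N_\alpha(X)$ over this set is $O(X^h)$. By the Borel–Cantelli lemma, for almost every $\alpha$, the function $N_\alpha$ is bounded if $h<0$, and is at most $X^{h+o(1)}$ if $h>0$.

Assume now that $h>0$. Choose a non-zero digit $e_j$ in $D_j$. Let $\mu_j$ be the law of $e_j+\sum_{i\ge1}\epsilon_ib_j^{-i}$, where the $\epsilon_i$ are independent and uniformly distributed in $D_j$. The product $\mu$ has dimension $m+h$, and its support $K$ lies in $\prod_j[1,b_j]$.

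By Theorems 1 and 2, there is a compact set $W_0$ of positive measure such that, for $\alpha'$ in $W_0$, the set
$$
Y(\alpha')=\{y_1:\ y_1(1,\alpha')\in K\}
$$
has dimension at least $h$. By Egorov's theorem, we may shrink $W_0$ so that $Y(\alpha')$ meets at least $X^{h-o(1)}$ intervals of the grid of mesh $1/X$, uniformly in $\alpha'$, as $X$ tends to infinity through the powers of $b_1$.

Multiplication of all coordinates by $b_1$ is a rotation of the torus $\prod_{j\ge2}\mathbb R_{>0}/b_j^{\mathbb Z}$. Let $W$ be the set of $\alpha$ whose forward orbit visits the image of $W_0$ infinitely often. By Poincaré's recurrence theorem, $W$ has positive measure. If the $1/\log b_j$ are linearly independent over $\mathbb Q$, the rotation is ergodic and $W$ has full measure. It remains to prove the lower bounds in (2.1) almost everywhere on $W$.

Let $\alpha$ be in $W$. There are arbitrarily large powers $X$ of $b_1$, and integers $k_j$, such that
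$$
\alpha'=(X\alpha_jb_j^{-k_j})_{j\ge2}\in W_0 .
$$
Each $\mathcal C_j$ is invariant under multiplication by powers of $b_j$, so $XY(\alpha')\subset Z(\alpha)$. In particular, $\dim Z(\alpha)\ge h$.

For $\xi$ in $XY(\alpha')$, truncate the admissible expansions of $\xi,\alpha_2\xi,\dots,\alpha_d\xi$ at the units digit. This produces at least $X^{h-o(1)}$ vectors $a$ such that $X\le a_1\le b_1X$ and $R_a\subset B(\alpha,C_\alpha/X)$. Each of these $R_a$ contains a cube of the grid of mesh $1/(2b_1X)$, and the ball contains only $O_\alpha(1)$ such cubes. One of the grid cubes therefore lies in at least $X^{h-o(1)}$ of the $R_a$.

Fix $\varepsilon>0$ and $M\ge1$. Let $U_M$ be the set of $\alpha''$ such that $N_{\alpha''}(b_1X)\ge X^{h-\varepsilon}$ for some $X\ge M$. We have shown that $U_M$ has positive upper density at every point of $W$. By Lebesgue's density theorem, it contains almost all of $W$. Letting $M\to\infty$ and $\varepsilon\to0$ along sequences finishes the proof. ∎

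## 6. Further results

We end with some complements on the hypotheses and conclusions of our theorems.

∗ *The independence assumption in Theorem 4 holds for most triples of primes.*

**Theorem 5.** *Let $b_1$ and $b_2$ be distinct primes. For every other prime $b_3$, with at most one exception, and for all digit sets with $h>0$, the equalities (2.1) hold for almost every $(\alpha_2,\alpha_3)$.*

*Proof.* Put $\omega=\log b_2/\log b_1$, which is irrational. A rational linear relation between the three numbers $1/\log b_j$ has the form
$$
1/\log b_3=u/\log b_1+v/\log b_2,\qquad uv\ne0 .
$$
It gives $u\,\omega\log b_3=\log b_2-v\log b_3$, so $b_3^\omega$ is algebraic. The number $b_1^\omega=b_2$ is algebraic as well. By the six exponentials theorem [9, Chapter II], $p^\omega$ cannot be algebraic for three distinct primes $p$. Now apply Theorem 4. ∎

∗ *In Theorem 1, the density need not belong to $L^p$ for any $p>1$ fixed in advance.* Take the product of Lebesgue measure on $[1,2]$ and the natural measure on the numbers in $[0,1]$ with digits $0$ and $1$ in base $b$. Then $\nu([0,\delta])\gg\delta^{\log2/\log b}$. By Hölder's inequality, $\nu$ has no $L^p$ density once $\log2/\log b<1-1/p$.

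∗ *The centre cannot be moved to infinity.* The square of the middle-third Cantor set has null coordinate projections. For products of Cantor measures in independent bases, the orthogonal projections can be singular in a residual set of directions [13].

∗ *Self-similarity cannot be replaced by Ahlfors regularity.* If $\mathcal C$ is the middle-third Cantor set, then $\{(y,yz):1\le y\le2,\ z\in\mathcal C\}$ is Ahlfors regular, has dimension greater than one, and is not visible from the origin.
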